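# Automorphism groups of Coxeter groups are of type VF

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be any finitely generated Coxeter group. We show that $\mathrm{Out}(W)$ is virtually an iterated semidirect product of groups of Fouxe-Rabinovitch type. It follows that $\mathrm{Aut}(W)$ and $\mathrm{Out}(W)$ virtually have finite classifying spaces, and in particular are finitely presented. We also show that $\mathrm{Out}(W)$ satisfies the Tits alternative and is either large or virtually abelian.

## 1. Introduction

The symmetries of a finite root system, modulo its Weyl group, are its diagram automorphisms. Oshima [Osh] extends this to a classification of embeddings of finite root systems, and computes the symmetries of a subsystem induced by its normalizer. For an infinite Coxeter group $W$, the corresponding basic problem is to describe $\mathrm{Out}(W)$, which is often infinite. This is part of the strong form of the isomorphism problem [Mü2, Problem 2]. All Coxeter groups below have finite rank.

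**Previous results.** Fioravanti [Fio] recently proved Mühlherr's Twist Conjecture and deduced that $\mathrm{Aut}(W)$ is finitely generated. Carette [Car] proved that $\mathrm{Out}(W)$ is residually finite and virtually torsion-free. More was known in special cases:

- $\mathrm{Out}(W)$ is finite for 2-spherical groups [HRT] and for twist-rigid groups [CP].
- For free products of finite groups, $\mathrm{Out}(W)$ acts properly and cocompactly on a contractible complex [MM].
- For right-angled $W$, the group $\mathrm{Aut}(W)$ is finitely presented [Mü1], and $\mathrm{Out}(W)$ is large or virtually abelian [SS].

To my knowledge, even finite presentability of $\mathrm{Aut}(W)$ was open in general.

**New results.** A group has *type F* if it has a finite classifying space, and *type VF* if a finite-index subgroup has type F. It is *large* if a finite-index subgroup maps onto a non-abelian free group. Let $W$ be an arbitrary Coxeter group.

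**Theorem A.** *The groups $\mathrm{Aut}(W)$ and $\mathrm{Out}(W)$ have type VF. In particular they are finitely presented, of type $F_\infty$, and of finite virtual cohomological dimension.*

**Theorem B.** *The group $\mathrm{Out}(W)$ has a finite-index subgroup*
$$N_1\rtimes(N_2\rtimes(\cdots\rtimes N_m)).$$
*Each $N_j$ has finite index in a framed Fouxe-Rabinovitch group $F(Q_1,\dots,Q_k)$, defined in §3. Each $Q_i$ is commensurable with the centralizer of a finite parabolic subgroup in a Coxeter subgroup of $W$.*

**Theorem C.** *The group $\mathrm{Out}(W)$ is large or virtually abelian. In particular it has property (T) only if it is finite.*

**Corollary D.**

1. *Every subgroup of $\mathrm{Out}(W)$ is virtually solvable or contains a non-abelian free group.*
2. *$\mathrm{Out}(W)$ is infinite if and only if some Coxeter generating set has a partition $A\sqcup C\sqcup B$ such that $A,B\neq\emptyset$, $m_{ab}=\infty$ for all $a\in A$ and $b\in B$, and $C$ has infinite centralizer in $W_{B\cup C}$.*

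**Method.** We induct over relative automorphism groups, as Day and Wade [DW] do for right-angled Artin groups. We encode the relative data in a larger Coxeter graph. If that graph has a separator with infinite centralizer in $W$, we split off a normal Fouxe-Rabinovitch group (§6). This step uses the minimal splittings of Mihalik and Tschantz [MT], and Carette's idea of rigidifying by a maximal finite subgroup. If there is no such separator, a root-system analogue of Whitehead's cut-vertex argument shows that the relative group is finite (§5). The Twist Conjecture is not used.

## 2. Preliminaries

We write $c_g$ for $x\mapsto gxg^{-1}$, and $Z$, $N$ for centralizers and normalizers.

The *graph* of a Coxeter system $(W,S)$ has vertex set $S$, with $s\ne t$ adjacent if $m_{st}<\infty$. A *separator* is a set of vertices, possibly empty, whose complement is disconnected. "Component" refers to this graph, and $\partial A$ is the set of neighbours of $A$ outside $A$. The irreducible components of a subset $X\subseteq S$ are called its *factors*. We write $X^\perp$ for the set of generators outside $X$ that commute with $X$, and $\Phi_X$ for the root system of $W_X$. Two reflections *cross* if they generate a finite group.

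We use the following standard facts; see [Dav] for background.

**(P1) Conjugacy** ([Deo, Prop. 5.5], [BH]). Let $K\subseteq S$ and $x\notin K$. If the factor $J$ of $K\cup\{x\}$ containing $x$ is spherical, conjugating $K$ by the product of longest elements $w_Jw_{J\setminus x}$ is an *elementary move*. If $W_K\le gW_Xg^{-1}$, then $g\in W_KdW_X$, where $d^{-1}$ is a product of successive elementary moves taking $K$ into $X$. Hence:

- (a) $K$ is conjugate to a subset of $X$, and its non-spherical factors lie in $X$. If $|K|=|X|$, then $W_K=gW_Xg^{-1}$.
- (b) If every generator outside $K$ that is adjacent to all of $K$ lies in $K^\perp$, then $K\subseteq X$ and $g\in W_{K\cup K^\perp}W_X$.

**(P2) Centralizers** [Deo]. Let $J$ be irreducible and non-spherical, and let $J_0\subsetneq J$. Then $Z_W(J)=W_{J^\perp}$, and both $W_J/W_{J_0}$ and $\Phi_J\setminus\Phi_{J_0}$ are infinite. Coxeter groups have finite centre. For every $X$, the subgroup $W_XZ_W(X)$ has finite index in $N_W(W_X)$.

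**(P3) Finite subgroups.** The group $W$ is linear over $\mathbb Q$, residually finite and virtually torsion-free. If $M$ is a maximal spherical subset, then $W_M$ is a maximal finite subgroup and is self-normalizing. If $K$ is spherical, then $Z_W(K)$ has finitely many orbits on the finite subgroups containing $W_K$. It also acts properly and cocompactly on the fixed set of $W_K$ in the CAT(0) Davis complex.

**(P4) Cliques.** A group generated by finitely many pairwise crossing reflections has property FA [Ser]. Every FA subgroup is conjugate into $W_e$ for some clique $e$. The maximal FA subgroups are the conjugates of the $W_e$ with $e$ a maximal clique [MT]. These subgroups are self-normalizing by (P1b), and $\mathrm{Out}(W_e)$ is finite [HRT].

Call an automorphism *pure* if it agrees on each clique with some inner automorphism. By (P4), the pure automorphisms form a finite-index subgroup of $\mathrm{Aut}(W)$.

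The next observation comes from [MT].

**Lemma 2.1.** *Let $W$ act on a tree without inversions. If $x,x'\in S$ have no common fixed vertex, then some separator fixes an edge and separates $x$ from $x'$.*

*Proof.* Take an edge between the fixed trees of $x$ and $x'$, and let $C$ be the set of generators fixing it. The fixed tree of any other generator lies on one side of this edge. Adjacent generators have a common fixed vertex. ∎

Recall also that a set of generators has a common fixed vertex as soon as every pair of them does.

## 3. Framed Fouxe-Rabinovitch groups

Let $Q=Q_1*\cdots*Q_k$, where trivial factors are allowed. For $g=(g_i)\in Q^k$, let $\alpha_g$ be the endomorphism of $Q$ equal to $c_{g_i}$ on $Q_i$. The set
$$\mathfrak F=\{g\in Q^k:\alpha_g\in\mathrm{Aut}(Q)\},\qquad (g\cdot h)_i=\alpha_g(h_i)\,g_i,$$
is a group, and $\alpha_{g\cdot h}=\alpha_g\alpha_h$. The constant tuples form a normal subgroup $\Delta$. We define
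$$F=F(Q_1,\dots,Q_k)=\mathfrak F/\Delta,$$
and identify $F$ with the complement $\{g\in\mathfrak F:g_1=1\}$ of $\Delta$.

Let $\pi_i:Q\to Q_i$ be the projection. Since $\pi_i\alpha_g=c_{\pi_i(g_i)}\pi_i$, the formula
$$\lambda_{ij}(g)=\pi_i(g_j^{-1}g_i)\qquad(i\ne j)$$
defines a surjective homomorphism $F\to Q_i$.

A semidirect product of two groups of type VF has type VF. To see this, use a characteristic finite-index subgroup of type F in the normal factor. Free products of groups of type VF also have type VF.

**Proposition 3.1.** *If all $Q_i$ have type VF, then so does $F$. If $k=2$, then $(\lambda_{12},\lambda_{21}):F\to Q_1\times Q_2$ is an isomorphism.*

*Proof.* If $Q_i=1$ for all $i>p$, where $p\ge1$, then forgetting the last coordinates gives
$$F\cong Q^{k-p}\rtimes F(Q_1,\dots,Q_p).\tag{3.1}$$
As $F(Q_1)=1$, we may assume that $k\geq2$ and that all $Q_i$ are nontrivial.

Consider the minimal $Q$-trees with trivial edge stabilizers and no redundant vertices, whose nontrivial vertex stabilizers are the conjugates of the $Q_i$. Order them by collapse. This poset is the spine of relative outer space, and it is contractible [GL, §4]. The group $F$ acts on it through $\mathrm{Out}(Q)$.

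Each such tree $T$ has a finite fundamental subtree $T_0$ whose nontrivial stabilizers are $g_iQ_ig_i^{-1}$, for some $g\in\mathfrak F$. Hence there are finitely many orbits. To compute stabilizers, we may assume that $T_0$ has vertices $x_i$ with stabilizer $Q_i$. Let $n_i$ be the valence of $x_i$ in $T_0$.

Suppose that $g$ stabilizes $T$. The $\alpha_g$-equivariant automorphism of $T$ acts trivially on $T/Q$, since all leaves of $T_0$ are among the $x_i$. Thus $g$ also fixes every collapse of $T$. The automorphism sends $x_i$ to $g_ix_i$, and sends each edge $\varepsilon$ of $T_0$ to $u_\varepsilon\varepsilon$ for a unique $u_\varepsilon\in Q$. Edges meeting at a vertex with trivial stabilizer have the same $u_\varepsilon$. For an edge $\varepsilon$ at $x_i$ we have $u_\varepsilon^{-1}g_i\in Q_i$.

The elements $u_\varepsilon^{-1}g_i$ determine $g$ modulo $\Delta$. They take arbitrary values, since we may conjugate all factors beyond $\varepsilon$ by an element of $Q_i$. If $x_j$ lies beyond $\varepsilon$, then $g_j^{-1}u_\varepsilon$ is a product of elements of factors other than $Q_i$, so $u_\varepsilon^{-1}g_i=\lambda_{ij}(g)$. Thus the maps $\lambda_{ij}$ identify the stabilizer of $T$ with $\prod Q_i^{n_i}$.

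Choose normal finite-index subgroups $Q_i^0\le Q_i$ of type F. The normal finite-index subgroup $\bigcap\lambda_{ij}^{-1}(Q_i^0)$ acts cocompactly on the spine. Its simplex stabilizers are products of the $Q_i^0$, so it has type F [Geo, §7.3]. ∎

## 4. Relative groups

Fix $W$, the cardinality $n$ of one of its Coxeter generating sets, and a torsion-free characteristic finite-index subgroup $W^0$.

A *pin* is a tuple $(Z_1,\dots,Z_r)$ of subgroups of $W$, with $1\le r\le2n$, such that
$$\bigcap_a N_W(Z_a)=\bigcap_a Z_a.$$
Pins are conjugated simultaneously. A *realization* of a set $\mathcal G$ of conjugacy classes of pins consists of a Coxeter generating set $S$ of size $n$, together with a representative of each class whose entries are standard parabolic subgroups.

We call $\mathcal G$ *admissible* if it has a realization. Then $|\mathcal G|$ is bounded in terms of $n$. Let $G(\mathcal G)\le\mathrm{Out}(W)$ be the subgroup fixing each class in $\mathcal G$. Thus $G(\emptyset)=\mathrm{Out}(W)$.

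Given a realization, enlarge $(W,S)$ as follows. For each representative $(Z_1,\dots,Z_r)$, add commuting involutions $y_1,\dots,y_r$, and let $y_a$ commute with the standard generators of $Z_a$. Impose no other relations. This gives a Coxeter system $(\hat W,\hat S)$ with $\hat S=S\sqcup Y$ and graph $\hat\Gamma$. Let $\rho:\hat W\to W$ be the retraction killing $Y$.

An element $y\in Y$ is not conjugate into $\hat W_{\hat S\setminus y}$. The splitting of $\hat W$ over $\hat W_{y^\perp}$ therefore shows that $Z_{\hat W}(y)=\hat W_{\{y\}\cup y^\perp}$. In particular,
$$Z_W(y_a)=\rho(Z_{\hat W}(y_a))=Z_a.$$

Let $\varphi\in\mathrm{Aut}(W)$ represent an element of $G(\mathcal G)$. If $\varphi$ sends a representative pin to its conjugate by $u\in W$, put $\hat\varphi(y_a)=uy_au^{-1}$. By the definition of a pin, this does not depend on $u$. We obtain an extension $\hat\varphi\in\mathrm{Aut}(\hat W)$. The map $\varphi\mapsto\hat\varphi$ is a homomorphism, and it takes $c_w$ to $c_w$.

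Let $\mathcal A$ be the group of those $\varphi$ for which $\hat\varphi$ is pure. It contains $\mathrm{Inn}(W)$, and its image in $G(\mathcal G)$ has finite index. Put $\Omega=\{wxw^{-1}:w\in W,\ x\in\hat S\}$. Then $\hat\varphi(\hat S)\subseteq\Omega$ for all $\varphi\in\mathcal A$. The next lemma lets us take conjugators in $W$.

**Lemma 4.1.** *Let $h\in\hat W$.*

1. *If $x\in\hat S$ and $hxh^{-1}\in\Omega$, then $hxh^{-1}=\rho(h)x\rho(h)^{-1}$.*
2. *If $\varphi\in\mathcal A$ and $\hat\varphi(\hat W_X)=h\hat W_Xh^{-1}$, then $\hat\varphi(\hat W_X)=\rho(h)\hat W_X\rho(h)^{-1}$.*

*Proof.* Define a map on reflections by $\rho_*(hxh^{-1})=\rho(h)x\rho(h)^{-1}$. For $x\in S$ it is just $\rho$. For $x\in Y$ it is well defined because $\rho$ preserves $Z_{\hat W}(x)$. It fixes $\Omega$ pointwise, which gives (1).

The map $\rho_*$ sends the reflections of $h\hat W_Xh^{-1}$ into $\rho(h)\hat W_X\rho(h)^{-1}$. Applying this to $\hat\varphi(X)\subseteq\Omega$ gives one inclusion in (2). Equality follows from (P1a). ∎

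For $C\subseteq\hat S$, let $K(C)$ be the union of the spherical factors of $C$ that lie in $S$. Put
$$L(C)=C\setminus K(C),\qquad E(C)=S\cap L(C)^\perp.$$
Each factor of $L(C)$ is non-spherical or is a single element of $Y$. By (P2),
$$Z_W(L(C))=W_{E(C)},\qquad Z_W(C)=Z_{W_{E(C)}}(K(C)).\tag{4.1}$$

## 5. A finiteness criterion

**Proposition 5.1.** *If $Z_W(C)$ is finite for every separator $C$ of $\hat\Gamma$, then $G(\mathcal G)$ is finite.*

*Proof.* Let $\mathcal T$ be the set of reflections of $W$ that lie either

- in a finite standard parabolic subgroup, or
- in a finite subgroup of $W_{E(C)}$ containing $W_{K(C)}$, for some separator $C$.

By (P3) and (4.1), the set $\mathcal T$ is finite.

Let $\varphi\in\mathcal A$. For each maximal clique $e$ of $\hat\Gamma$, Lemma 4.1 provides $g_e\in W$ with $\hat\varphi=c_{g_e}$ on $e$. View the $g_e$ as vertices of the Davis complex $\Sigma$ of $(W,S)$. For a reflection $t\in W$, let $H_t\subset\Sigma$ be the wall of $\varphi(t)$. Every wall has this form.

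Call $t$ *active* if $H_t$ separates two of the $g_e$. There are finitely many active reflections. We will prove:

> An active reflection of maximal $S$-length belongs to $\mathcal T$.

This bounds the number of active reflections independently of $\varphi$, and hence bounds all distances $d(g_e,g_f)$. After composing with an inner automorphism, one of the $g_e$ is $1$. Only finitely many $\varphi$ then remain, and the proposition follows.

Say that $t$ *cuts* $x\in\hat S$ if $H_t$ separates some $g_e$ and $g_f$ with $x\in e\cap f$.

**Step 1.** *If $t$ cuts $x\in Y$, then $t$ commutes with $x$. If $t$ cuts $x\in S\setminus\{t\}$, then $t$ crosses $x$ and $xtx$ is active.*

For $x\in Y$, both $g_e$ and $g_f$ lie in the coset $g_eZ_W(x)$ of a standard parabolic subgroup. Hence $\varphi(t)\in g_eZ_W(x)g_e^{-1}=\varphi(Z_W(x))$.

For $x\in S$, the vertices $g_e$ and $\varphi(x)g_e=g_ex$ are separated only by $H_x$, and likewise for $f$. So $H_x$ has points on both sides of $H_t$, and the two walls meet. Moreover $H_{xtx}=\varphi(x)H_t$ separates $g_ex$ from $g_fx$. It therefore separates $g_e$ from $g_f$.

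Now let $t$ be active of maximal length, and suppose that $t\notin\mathcal T$. Let $\beta$ be its positive root in the root system of $\hat W$, and let $D$ be the set of vertices cut by $t$.

For a positive root $\gamma\ne\alpha_x$, conjugation by $x$ increases the length of the reflection $s_\gamma$ exactly when $(\gamma,\alpha_x)<0$. So Step 1 gives
$$(\beta,\alpha_x)\ge0\quad\text{for all }x\in D.$$

**Step 2.** *The reflection $t$ commutes with $L(D)$ and does not lie in $\hat W_D$.*

Let $J$ be a factor of $D$ that is not orthogonal to $\beta$, and put $J_0=\{x\in J:(\beta,\alpha_x)=0\}$. The functional $(\beta,\cdot)$ is non-negative on $\Phi_J^+$ and positive on $\Phi_J^+\setminus\Phi_{J_0}$.

Suppose $t\in\hat W_J$. Since $t$ negates this functional, it makes every root of $\Phi^+_J\setminus\Phi_{J_0}$ negative. That set is then finite, so $J$ is spherical by (P2) and $t\in\mathcal T$. Hence $t\notin\hat W_J$ for every such $J$, and so $t\notin\hat W_D$.

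Thus the orbit $\hat W_J\beta$ consists of positive roots. If $x_l\cdots x_1$ is a reduced word in $J$, then
$$(x_{i-1}\cdots x_1\beta,\alpha_{x_i})=(\beta,x_1\cdots x_{i-1}\alpha_{x_i})\ge0.$$
So no $\hat W_J$-conjugate of $t$ is longer than $t$, and the orbit is finite. By Tits' theorem, the stabilizer in $\hat W_J$ of the dominant functional $(\beta,\cdot)$ on the span of $\Phi_J$ is $\hat W_{J_0}$. Hence $\hat W_{J_0}$ has finite index in $\hat W_J$, and $J$ is spherical by (P2). By Step 1, $J$ is not a single element of $Y$. Therefore $J\subseteq K(D)$, which completes Step 2.

No maximal clique $e$ lies in $D$. Otherwise $\langle e,t\rangle$ would have FA, and (P4) would give $t\in\hat W_e\le\hat W_D$.

Let $A$ be a component of $\hat\Gamma-D$. Since $t$ cuts no vertex of $A$, the vertices $g_e$ with $e\cap A\ne\emptyset$ all lie in one closed half-space $\mathfrak h_A$ of $H_t$. As $t$ is active, two components give opposite half-spaces. In particular, each $\partial A$ is a separator.

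Fix a point $p\in\Sigma$ fixed by $\varphi(W_{K(D)})$. The next step contradicts the existence of two opposite half-spaces.

**Step 3.** *For every component $A$, the point $p$ lies in the interior of $\mathfrak h_A$.*

Put $C=\partial A$, $K=C\cap K(D)$ and $R=\langle K,t\rangle$. The group $R$ has FA and commutes with $C\setminus K$. If $R$ were finite, then $\langle K(C),t\rangle$ would be a finite subgroup of $W_{E(C)}$, giving $t\in\mathcal T$. So $R$ is infinite.

The convex set $\Sigma^{\varphi(W_K)}$ therefore misses $H_t$. It contains $p$, so it suffices to show that it meets $\mathfrak h_A$.

*Case 1: some vertex of $A$ is adjacent to all of $K$.* Choose a maximal clique $e\supseteq K$ meeting $A$. The cell $g_eW_K$ is invariant under $\varphi(W_K)$. It misses $H_t$, because $t\notin W_K$. Its centre is the required point.

*Case 2: no vertex of $A$ is adjacent to all of $K$.* We first show that a reflection $r\in R$ crossing some $a\in A$ lies in $\hat W_C$. Consider the tree of
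$$\hat W=\hat W_{A\cup C}*_{\hat W_C}\hat W_{\hat S\setminus A}.$$
Let $\varepsilon$ be its base edge, and let $v$ be the endpoint fixed by $\hat W_{A\cup C}$. The fixed tree of $a$ lies on the same side of $\varepsilon$ as $v$, so $r$ fixes a vertex on that side. Let $z$ be a vertex fixed by $R$. If $z$ is on the other side, then $r$ fixes $\varepsilon$, as claimed.

Otherwise, $W_K$ fixes the segment $[v,z]$, which avoids $\varepsilon$. By (P1b) applied in $\hat W_{A\cup C}$, the only edge at $v$ fixed by $W_K$ is $\varepsilon$. So $z=v$. By (P4), we have $R\le g\hat W_Xg^{-1}$ for some clique $X\subseteq A\cup C$ and some $g\in\hat W_{A\cup C}$. By (P1b), $K\subseteq X$ and $g\in\hat W_C\hat W_X$. The hypothesis of Case 2 forces $X\subseteq C$, so $R\le\hat W_C$. This proves the claim.

No $W_K$-conjugate $r$ of $t$ lies in $\hat W_C$. By the claim and Step 1, no such $r$ cuts a vertex of $A$. Let $\mathfrak h_r$ be the closed half-space of $H_r$ containing all $g_e$ with $e\cap A\neq\emptyset$.

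Each $s\in K$ belongs to one of these cliques $e$, since $K\subseteq\partial A$. Only $H_s$ separates $g_e$ from $\varphi(s)g_e$, so $\varphi(s)\mathfrak h_r=\mathfrak h_{srs}$. Hence $\bigcap_r\mathfrak h_r$ is a nonempty closed convex set invariant under the finite group $\varphi(W_K)$. It contains a fixed point, and it lies in $\mathfrak h_t=\mathfrak h_A$. ∎

## 6. Splitting off a Fouxe-Rabinovitch group

**Proposition 6.1.** *Suppose that, for some realization of $\mathcal G$, the graph $\hat\Gamma$ has a separator with infinite centralizer in $W$. Then there are an admissible $\mathcal G'\supsetneq\mathcal G$ and a finite-index subgroup*
$$N\rtimes G'\le G(\mathcal G).$$
*Here $G'$ has finite index in $G(\mathcal G')$, and $N$ has finite index in a group $F(Q_1,\dots,Q_k)$ as in Theorem B, with all $Q_i$ of type VF.*

*Proof.* Among all realizations and all such separators $C$, minimize $|C|$. Subject to this, maximize the number $k$ of components $A_1,\dots,A_k$ of $\hat\Gamma-C$. Write $K,L,E$ for $K(C),L(C),E(C)$, and put
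$$\hat V_i=\hat W_{A_i\cup C},\quad V_i=\hat V_i\cap W,\quad U=\hat W_C\cap W,\quad E_i=E\cap(A_i\cup C).$$
Let $T$ be the Bass–Serre tree of the star of groups with centre $\hat W_C$ and leaves $\hat V_i$.

**Step 1.** *If $C_1$ is a separator and $\hat W_{C_1}$ is conjugate into $\hat W_C$, then $C_1=C$.*

By (P1a) and Lemma 4.1, an element of $W$ conjugates $C_1$ into $C$. So $Z_W(C_1)$ is infinite. By minimality, $C_1$ is conjugate to $C$, and every component of $\hat\Gamma-C_1$ has boundary $C_1$. Also $L\subseteq C_1$, by (P1a) and because an element of $Y$ is conjugate to no other generator.

Suppose $C_1\ne C$. The set $C\setminus C_1\subseteq K$ is a clique, so some component $A'$ of $\hat\Gamma-C_1$ misses $C$. Then $A'\subseteq A_j$ for some $j$. The inclusion is proper, because $A_j$ also contains the nonempty set $C_1\setminus C$.

Put $B=\hat S\setminus A'$. In the tree of $\hat W_{A'\cup C_1}*_{\hat W_{C_1}}\hat W_B$, the group $\hat W_C$ fixes some edge and also the vertex stabilized by $\hat W_B$. It therefore fixes an edge at that vertex. By (P1a) and Lemma 4.1, we get $hC_1h^{-1}=C$ for some $h\in\hat W_B\cap W$. Thus
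$$\hat W=h\hat W_{A'\cup C_1}h^{-1}*_{\hat W_C}\hat W_B,$$
and $B\cup hA'h^{-1}$ is a Coxeter generating set of $\hat W$.

The clique attached to any pin lies in $B$ or in $A'\cup C_1$, and $h$ centralizes $C_1\cap Y$. So each such clique is either unchanged or conjugated as a whole by $h\in W$. Hence the new generating set comes from another realization of $\mathcal G$. In its graph, $C$ has at least $k+1$ complementary components. This contradicts the choice of $k$.

**Step 2.** *Each $A_i$ meets $S$. If $u\in W$ and $uV_iu^{-1}$ is standard parabolic, then $u\in V_i$.*

Suppose $A_i\subseteq Y$, and take $y\in A_i$. Let $y'$ be any generator attached to the same pin. If $y'\in C$, then $Z_W(C)\le Z_W(y')$. Otherwise $y'\in A_i$, so $Z_W(y')\le U$ is centralized by $Z_W(C)$.

Thus $Z_W(C)$ normalizes every entry of the pin, and so it lies in $Z_W(y)$. It also centralizes the Coxeter group $Z_W(y)$, whose centre is finite. This is a contradiction.

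It follows that no element of $S$ outside $V_i$ is adjacent to all standard generators of $V_i$. The second assertion now follows from (P1).

**Step 3.** *The group*
$$\mathcal A_C=\{\varphi\in\mathcal A:\hat\varphi(\hat W_C)=\hat W_C,\text{ and each }\hat\varphi(\hat V_i)\text{ is conjugate to }\hat V_i\}$$
*has finite-index image in $G(\mathcal G)$.*

Let $\varphi\in\mathcal A$. Apply Lemma 2.1 to $T$ with its action twisted by $\hat\varphi^{-1}$. We get a separator $C_1$ with $\hat W_{C_1}$ conjugate into $\hat\varphi(\hat W_C)$. Repeating the argument with a splitting over $C_1$ gives a separator $C_2$ with $\hat W_{C_2}$ conjugate into $\hat\varphi^{-1}(\hat W_{C_1})$, and hence into $\hat W_C$.

By Step 1, $C_2=C$. By (P1a), $\hat\varphi(\hat W_C)$ is then conjugate to $\hat W_{C_1}$. So the conjugacy class of $\hat W_C$ has a finite orbit.

If $\hat\varphi$ preserves this class, then Lemma 2.1 and Step 1 show that every $\hat\varphi^{\pm1}(\hat V_i)$ fixes a vertex of $T$. Hence $\hat\varphi$ permutes the maximal elliptic subgroups, which are the conjugates of the $\hat V_i$. By Lemma 4.1, composing with an inner automorphism of $W$ makes $\hat\varphi$ preserve $\hat W_C$ itself. This proves Step 3.

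**Step 4: the groups $Q_i$.** Put
$$\hat{\mathcal N}=N_{\hat W}(\hat W_C),\quad \mathcal N=\hat{\mathcal N}\cap W,\quad Q=\mathcal N/U,\quad Q_i=(\mathcal N\cap V_i)/U.$$
By (P1a), an edge of $T$ fixed by $\hat W_C$ has stabilizer exactly $\hat W_C$. So $\hat{\mathcal N}/\hat W_C$ acts on the fixed tree of $\hat W_C$ with trivial edge stabilizers, and the base star is a strict fundamental domain. This group is therefore the free product of the groups $(\hat{\mathcal N}\cap\hat V_i)/\hat W_C$.

By Lemma 4.1 with $\varphi=\mathrm{id}$, the map $\rho$ retracts this free product onto $Q$ and its factors onto the $Q_i$. Hence
$$Q=Q_1*\cdots*Q_k.$$

Let $\Lambda=Z_W(C)\cap W^0$. It meets $U$ trivially, because $\hat W_C$ has finite centre. Applying $\rho$ to the last statement of (P2) shows that $\Lambda U$ has finite index in $\mathcal N$. We may thus regard $\Lambda$ as a normal finite-index subgroup of $Q$. By (4.1),
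$$\Lambda_i:=\Lambda\cap Q_i=W^0\cap Z_{W_{E_i}}(K).$$
This group has type F by (P3). So $Q_i$ has type VF and is as described in Theorem B. Let $\mathfrak F$ and $F$ be the groups of §3 for these factors.

Let $\varphi\in\mathcal A_C$. The vertex stabilized by $\hat\varphi(\hat V_i)$ is fixed by $\hat W_C$. Using Lemma 4.1, we obtain
$$\hat\varphi(\hat V_i)=g_i\hat V_ig_i^{-1}\quad\text{with }g_i\in\mathcal N.\tag{6.1}$$
The automorphism of $Q$ induced by $\varphi$ takes $Q_i$ to $g_iQ_ig_i^{-1}$. So $Q$ is the free product of these conjugates, and any tuple $(g_i)$ satisfying (6.1) defines an element of $\mathfrak F$.

**Step 5: the normal subgroup.** The set $\mathfrak F^0=\mathfrak F\cap\Lambda^k$ is a subgroup of $\mathfrak F$. It has finite index, because its cosets are determined by the images of $g$ and $\alpha_g$ in the finite sets $(Q/\Lambda)^k$ and $\mathrm{Hom}(Q,Q/\Lambda)$.

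For $g\in\mathfrak F^0$, let $\theta(g)$ be the endomorphism of $\hat W$ equal to $c_{g_i}$ on $\hat V_i$. It fixes $\hat W_C$ pointwise, maps $W$ into $W$, and induces the identity on $W/W^0$. It induces $\alpha_g$ on $Q$, and hence restricts to $\alpha_g$ on $\Lambda$. It follows that $\theta(g\cdot h)=\theta(g)\theta(h)$. In particular, each $\theta(g)$ is an automorphism.

Every clique lies in some $A_i\cup C$. So $\theta(g)$ is pure, and it is the extension of an element of $\mathcal A_C$, which we also denote by $\theta(g)$.

The group $\Theta=\theta(\mathfrak F^0)$ consists exactly of those $\varphi\in\mathcal A_C$ for which $\hat\varphi$

- fixes $\hat W_C$ pointwise, and
- agrees on every $W$-conjugate of every $\hat V_i$ with conjugation by some element of $W^0$.

Indeed, on $w\hat V_iw^{-1}$ the map $\theta(g)$ is conjugation by $\theta(g)(w)g_iw^{-1}\in W^0$. Conversely, the conjugators on the $\hat V_i$ lie in $\Lambda$ and satisfy (6.1). This description shows that $\Theta$ is normal in $\mathcal A_C$.

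**Step 6: a new pin.** Choose a maximal spherical subset $M_i$ of $E_i$ containing $K$. Put $P_i=\langle U,M_i\rangle$, so that $P_i\cap W_{E_i}=W_{M_i}$. Let
$$\tau=(V_1,\dots,V_k,P_1,\dots,P_k).$$
By Step 2, we have $k\le n$, and the common normalizer of the entries is $U$. So $\tau$ is a pin, and $\mathcal G'=\mathcal G\cup\{[\tau]\}$ is admissible.

Suppose that $[\tau]\in\mathcal G$. By Step 2, its chosen representative is $\tau$ itself. Let $v_i,p_i\in Y$ be the generators attached to $V_i,P_i$. They form a clique, which after renumbering lies in $A_1\cup C$.

Since $v_2$ has a neighbour in $A_2$, it lies in $C$. So the infinite group $Z_W(C)$ equals $Z_{W_{E_2}}(K)$, and (P3) gives $M_2\ne K$. Then $p_2$ has a neighbour in $A_2$, so $p_2\in C$ as well. This gives $Z_W(C)\le P_2\cap W_{E_2}=W_{M_2}$, a contradiction. Hence $\mathcal G'\ne\mathcal G$.

**Step 7.** *Let $\mathcal B$ be the stabilizer of $\tau$ in $\mathcal A_C$. Then $\Theta\mathcal B$ has finite index in $\mathcal A_C$.*

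Take $\varphi$ and $g_i$ as in (6.1). The automorphism $c_{g_i}^{-1}\hat\varphi$ preserves $W$, $\hat V_i$, $\hat W_C$ and the set of reflections. It therefore permutes the irreducible factors of $\hat W_C$, and preserves $W_K$ and $\hat W_L$. By (4.1) it preserves $W_{E_i}$. So it takes $W_{M_i}$ to a finite subgroup $R_i$ of $W_{E_i}$ containing $W_K$.

By (P3), after multiplying $g_i$ on the right by an element of $Z_{W_{E_i}}(K)$, we may assume that $R_i$ belongs to a fixed finite list. Thus $\varphi(\tau)$ is one of the tuples
$$\tau(g,R)=\big((g_iV_ig_i^{-1})_i,\ (g_i\langle U,R_i\rangle g_i^{-1})_i\big),\qquad g\in\mathfrak F,$$
with finitely many choices for $R=(R_i)$. Since $\theta(h)\tau(g,R)=\tau(h\cdot g,R)$, the normal subgroup $\Theta$ has finitely many orbits on $\mathcal A_C\tau$. This proves Step 7.

**Step 8.** *Only finitely many $g\in\mathfrak F^0$ with $g_1=1$ have $\theta(g)\tau$ conjugate to $\tau$.*

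Suppose $\theta(g)\tau=w\tau w^{-1}$. By Step 2, each $w^{-1}g_i$ lies in $V_i$ and normalizes $P_i$. In particular, $w\in V_1$.

For $i\ne1$ we therefore have $g_i\in V_1V_i\cap W_E$. The deletion condition gives $g_i=ab$ with $a\in W_{E_1}$ and $b\in W_{E_i}$. Then $w^{-1}a\in V_1\cap V_i=U$. So $a$ normalizes $P_1$, and $b$ normalizes $P_i$. Hence $a$ normalizes $P_1\cap W_{E_1}=W_{M_1}$, and likewise $b$ normalizes $W_{M_i}$. By (P3), $g_i$ lies in the finite set $W_{M_1}W_{M_i}$.

**Conclusion.** Constant tuples give inner automorphisms. So the image $\bar\Theta$ of $\Theta$ in $\mathrm{Out}(W)$ is the image of $F\cap\mathfrak F^0$. By Step 8, the map $F\cap\mathfrak F^0\to\bar\Theta$ has finite kernel, and $\bar\Theta\cap G(\mathcal G')$ is finite.

By Proposition 3.1, $\bar\Theta$ has a torsion-free characteristic finite-index subgroup $N$ that is isomorphic to a finite-index subgroup of $F$. Let $G'$ be the image of $\mathcal B$. It normalizes $N$, and $N\cap G(\mathcal G')=1$. By Steps 3 and 7, the group $N\rtimes G'$ has finite index in $G(\mathcal G)$. Its intersection with $G(\mathcal G')$ is $G'$, which therefore has finite index in $G(\mathcal G')$. ∎

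## 7. Proofs of Theorems A and B and Corollary D

**Theorem B.** Start with $\mathcal G_0=\emptyset$ and apply Proposition 6.1 as long as possible. Admissible sets have bounded size, so the process stops at some $\mathcal G_m$. By Proposition 5.1, $G(\mathcal G_m)$ is finite.

A finite-index subgroup $H$ of $N\rtimes G'$ contains $(H\cap N)\rtimes(H\cap G')$ with finite index. The decomposition therefore follows by descending induction. ∎

**Theorem A.** For $\mathrm{Out}(W)$, combine Theorem B with Proposition 3.1.

For $\mathrm{Aut}(W)$ we follow [Car]. The automorphisms fixing a given maximal finite subgroup pointwise map onto a finite-index subgroup of $\mathrm{Out}(W)$, with finite kernel by (P3). The group $\mathrm{Aut}(W)$ is residually finite, since $W$ is finitely generated and residually finite. So a finite-index subgroup $H$ of this stabilizer meets $\mathrm{Inn}(W)$ trivially. Then $\mathrm{Inn}(W)\rtimes H$ has finite index in $\mathrm{Aut}(W)$, and both factors have type VF. ∎

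**Corollary D(1).** The Tits alternative passes to subgroups, extensions and finite-index overgroups. So it suffices to treat the groups $F$ of Theorem B.

Each $Q_i$ is linear over $\mathbb Q$, so it embeds in $H_i=\mathrm{SL}_d(\mathbb Q)$ for some odd $d\ge3$. The group $H_i$ is countable and centreless, it satisfies the Tits alternative, and $\mathrm{Out}(H_i)$ is solvable. Letting $g$ act by $c_{g_i}$ on $H_i$ embeds $\mathfrak F$ in $\mathrm{Aut}(H)$, where $H=H_1*\cdots*H_k$.

Horbez [Hor] proved that if countable groups $H_i$ and all $\mathrm{Out}(H_i)$ satisfy the Tits alternative, then so does the subgroup of $\mathrm{Out}(H)$ preserving the conjugacy classes of the $H_i$. The group $H$ satisfies it by Kurosh's theorem. The claim follows. ∎

**Corollary D(2).** Given such a partition, take $z\in Z_{W_{B\cup C}}(C)$ of infinite order. Consider the automorphism equal to $c_{z^l}$ on $W_{A\cup C}$ and to the identity on $W_{B\cup C}$. Both subgroups are self-normalizing. So if this automorphism is inner, then $z^l$ lies in the product of their finite centres. This happens for only finitely many $l$.

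Conversely, suppose that $\mathrm{Out}(W)$ is infinite. Then $F$ is infinite at some step. By Proposition 3.1 and (3.1), either some $Q_i$ is infinite, or $k\ge3$ and two of the $Q_i$ are nontrivial. In both cases, a proper subfamily of the $V_i$ generates a group meeting $\Lambda$ in an infinite subgroup. Since every $A_i$ meets $S$, this gives the required partition of $S$, with middle part $C\cap S$. ∎

## 8. Proof of Theorem C

Consider one application of Proposition 6.1. The group $\mathcal B$ preserves each $\hat V_i$, and $\chi\theta(g)\chi^{-1}=\theta((\chi(g_i))_i)$ for $\chi\in\mathcal B$. Inner automorphisms in $\mathcal B$ come from $U$ and act trivially on $Q$. So $G'$ acts on $Q$ preserving each $Q_i$, and it acts coordinatewise on $N\le F$.

Call the application *tame* if one of the following holds:

- $k=2$;
- at most one $Q_i$ is nontrivial;
- exactly two $Q_i$ are nontrivial, and both have order $2$.

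A finite-index subgroup of $\mathrm{Out}(W)$ maps onto a finite-index subgroup of each $G(\mathcal G_j)$. So $\mathrm{Out}(W)$ is large as soon as one of the groups $N\rtimes G'$ is large.

### 8.1. Some application is not tame

Suppose first that all nontrivial $Q_i$ have order $2$. Then there are at least three of them, and $G'$ acts trivially on $Q$. Forgetting the other factors maps $F$ onto a finite-index subgroup of
$$\mathrm{Out}(\mathbb Z/2*\mathbb Z/2*\mathbb Z/2)\cong\mathrm{PGL}_2(\mathbb Z).$$
So $N\times G'$ is large.

Otherwise we may assume that $k\ge3$, $|Q_1|\ge3$ and $Q_2\ne1$. The $Q_i$ are finitely generated and residually finite. Choose characteristic finite quotients $\bar Q_1,\bar Q_2$ of orders at least $3$ and $2$. Projecting the first three coordinates gives a homomorphism
$$F\to F(\bar Q_1,\bar Q_2,1)\cong(\bar Q_1*\bar Q_2)\rtimes(\bar Q_1\times\bar Q_2),$$
whose image contains $\bar Q_1*\bar Q_2$. It is invariant under a finite-index subgroup of $G'$. Again $N\rtimes G'$ is large.

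### 8.2. Invariant trees

Assume from now on that all applications are tame. To the $j$-th application we associate a splitting of $W$ with edge groups $U$, as follows.

- If $k=2$, take $V_1*_UV_2$. Every element of $F$ has the form $(1,q_1q_2)$ with $q_i\in Q_i$.
- If $k\ge3$ and only $Q_1$ is nontrivial, take the star with centre $V_1$ and the other $V_i$ as leaves.
- If $k\ge3$ and only $Q_1,Q_2$ are nontrivial, take the star with centre $\langle V_1,V_2\rangle$ and the other $V_i$ as leaves. Pass to the finite-index subgroup of $N$ on which $g_1=g_2=1$.

In each case $N\rtimes G'$ preserves the splitting, and $N$ acts by a conjugation on each vertex group. So the preimage of $N\rtimes G'$ in $\mathrm{Aut}(W)$ acts on the Bass–Serre tree $T_j$.

The edge stabilizers of this action are separable. Indeed, an edge stabilizer consists of the automorphisms preserving both incident vertex groups. These vertex groups are parabolic, hence are stabilizers of vectors in a linear representation of $W$, and so are separable in $W$. An automorphism that moves one of them is therefore detected in a characteristic finite quotient.

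We also use the standard *wall trees*. Distinct walls in one $W^0$-orbit are disjoint, since $W^0$ is normal and torsion-free. So each of the finitely many orbits is dual to a $W^0$-tree, which we subdivide to avoid inversions. Its edge stabilizers are stabilizers of roots, hence separable. Every nontrivial element of $W^0$ is hyperbolic in some wall tree, because its axis in the Davis complex crosses some wall transversally.

**Lemma 8.1.** *Let $\Xi\le W^0$ contain a non-abelian free group. Let $H\le\mathrm{Aut}(\Xi)$ be finitely generated, contain a finite-index subgroup of $\mathrm{Inn}(\Xi)$, and consist of restrictions of automorphisms of $W$. Then $H$ is large.*

*Proof.* We may replace $H$ by a finite-index subgroup. We may also replace $\Xi$ by a derived subgroup and $H$ by its image under restriction.

We examine $T_1,\dots,T_m$ in order, and then the wall trees. On reaching $T_j$, we will know that the elements of $H$ extend to automorphisms representing elements of $G(\mathcal G_{j-1})$. Since $G(\mathcal G_m)$ is finite, on reaching the wall trees we may assume that they are conjugations by elements of $W^0$. In either case, after passing to finite index, a group $\tilde H$ of extensions maps onto $H$ and acts on the current tree with separable edge stabilizers.

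Suppose that $\Xi$ contains two hyperbolic elements with disjoint axes. The kernel of $\tilde H\to H$ commutes with the action of $\Xi$, so it acts trivially on the minimal $\Xi$-subtree. Thus $H$ acts on this subtree. The action is minimal, hence cocompact, and the subtree is not a line.

Choose two edges at each of finitely many representative vertices, and three edges at one of them. By separability, some normal finite-index subgroup identifies no two of the chosen edges. Its quotient graph is finite, with all valences at least $2$ and one valence at least $3$. The fundamental group of this graph is non-abelian free and is a quotient of that subgroup. So $H$ is large.

Suppose instead that there are no such hyperbolic elements. Then $\Xi$ fixes a vertex, fixes an end, or preserves a line. So every element of the second derived subgroup $\Xi''$ is elliptic. Replace $\Xi$ by $\Xi''$.

If the current tree is $T_j$, the new $\Xi$ fixes a vertex. Indeed, its finitely generated subgroups fix vertices, and the vertex groups are parabolic. Since chains of parabolic subgroups have bounded length, $\Xi$ lies in the parabolic closure of one of its finitely generated subgroups.

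An extension $c_w\theta(g)\chi$, with $\chi\in\mathcal B$, therefore agrees on $\Xi$ with some $c_{w'}\chi$. The latter represents an element of $G(\mathcal G_j)$, so we can proceed to the next tree.

If the first alternative never occurs, then some derived subgroup of the original $\Xi$ has no hyperbolic element in any wall tree. That subgroup is trivial, which is impossible because $\Xi$ contains a non-abelian free group. ∎

### 8.3. Some $Q_i$ is not virtually abelian

Subgroups of Coxeter groups are large or virtually abelian [NV]. So $\Lambda_i$ contains a non-abelian free group. For $l\ne i$, the formula
$$(g,\chi)\mapsto c_{\lambda_{il}(g)}\circ\chi$$
defines a homomorphism $N\rtimes G'\to\mathrm{Aut}(\Lambda_i)$. The source is finitely generated by §7, and $\lambda_{il}$ maps $F$ onto $Q_i$. So the image satisfies the hypotheses of Lemma 8.1, and $N\rtimes G'$ is large.

### 8.4. All $Q_i$ are virtually abelian, in every application

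Let $\Xi_i$ be a free abelian characteristic finite-index subgroup of $\Lambda_i$. We claim that $G'$ acts on $\Xi_i$ through a finite group.

Consider the reflections $r\in W_{E_i}$ for which $\langle K,r\rangle$ is finite. By (P3) they form finitely many $\Xi_i$-orbits. Hence there are finitely many subgroups $Z_{\Xi_i}(r)$, and $G'$ permutes them.

A nontrivial $\xi\in\Xi_i$ has an axis in the fixed set of $W_K$ in the Davis complex of $W_{E_i}$. This axis crosses the wall of some such $r$ transversally. The abelian group $\Xi_i$ acts edge-transitively on the tree dual to the $\Xi_i$-orbit of this wall, and $\xi$ is hyperbolic there. So the tree is a line, $\Xi_i/Z_{\Xi_i}(r)\cong\mathbb Z$, and $\xi\notin Z_{\Xi_i}(r)$.

Thus $\Xi_i$ embeds in a product of finitely many infinite cyclic quotients, which $G'$ permutes. This proves the claim.

In the first two tame cases, the maps $\lambda_{il}$ embed $F$ equivariantly in a product of copies of the $Q_i$. In the third, $F$ is virtually abelian by (3.1), and $G'$ acts trivially on it. So in every case $G(\mathcal G_{j-1})$ is commensurable with $\mathbb Z^d\times G(\mathcal G_j)$ for some $d$. By descending induction, $\mathrm{Out}(W)$ is virtually abelian. This completes the proof of Theorem C. ∎
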